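\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{DKP hierarchy and the Schottky problem\\ for Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of Novikov's conjecture for Prym varieties of unramified double covers. An indecomposable principally polarized abelian variety is such a Prym variety, irreducible nodal covers being allowed, if and only if its theta-function gives a Zariski dense solution to the first two equations of the DKP hierarchy. Density is automatic for simple abelian varieties and cannot be omitted in general. The elliptic curve of the dispersionless DKP hierarchy is the case of the same construction in which the Prym variety is a point.
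\end{abstract}

\tableofcontents

\section{Introduction}

The Pfaffian relative of the KP hierarchy goes by three names: the DKP hierarchy \cite{JM}, the coupled KP hierarchy \cite{HO} and the Pfaff lattice \cite{AHM}. Its tau-function depends on an integer $n$ and on continuous times $x,y,t,\dots$. In Hirota's notation the first two equations are
\begin{align}
(D_x^4+3D_y^2-4D_xD_t)\,\tau_n\cdot\tau_n&=24\,\tau_{n+1}\tau_{n-1},\label{E1}\\
(D_x^3+2D_t-3D_xD_y)\,\tau_{n+1}\cdot\tau_n&=0.\label{E2}
\end{align}
K.~Takasaki \cite{T1,T2} found an elliptic curve in the dispersionless limit of this hierarchy. V.~Akhmedova and A.~Zabrodin \cite{AZ} uniformized the curve, reduced the limiting hierarchy to one equation containing the ratio of Jacobi functions $\vartheta_1/\vartheta_4$, and related its reductions to the elliptic L\"owner equation. They asked why Pfaffians should lead to elliptic functions, and what geometry the hierarchy describes. For recent work on this curve see \cite{SZ,Z}.

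The dispersionless versions of (\ref{E1}), (\ref{E2}) say that $\tau=e^Q$ is a solution, where $Q$ is the quadratic Taylor term of the free energy at an arbitrary point. We ask the same question about a Gaussian multiplied by a theta-function:
\begin{equation}\label{tau}
\tau_n=e^{Q(n,x,y,t)}\,\theta(Z+nW+xU+yV+tT).
\end{equation}
Here $Q$ is a quadratic form, $\theta$ is the theta-function of a principally polarized abelian variety $X=\CC^g/\Lambda$, and $U,V,T,W\in\CC^g$. For the KP equation the answer was conjectured by S.~Novikov and proved by T.~Shiota \cite{Sh1}: an indecomposable $X$ gives a solution exactly when it is a Jacobian.

We call (\ref{tau}) a \emph{dense solution} if it satisfies (\ref{E1}), (\ref{E2}) for all $Z$, if $U\ne0$ and $W\notin\Lambda$, and if $\ZZ W+\CC U+\CC V$ is Zariski dense in $X$. The last condition is automatic when $X$ has no non-trivial proper abelian subvarieties. By a \emph{Prym variety} we mean that of a compact Riemann surface $\Gamma$ with an involution $\sigma$ whose fixed points, if there are any, are glued in pairs. These are the classical Prym varieties of unramified double covers together with their irreducible degenerations in the sense of A.~Beauville \cite{B}. Let $K$ denote the vector of second order theta-functions, which defines the Kummer map.

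\begin{theorem}
For an indecomposable principally polarized abelian variety $X$ of dimension $g\ge2$ the following are equivalent.
\begin{itemize}
\item[\rm(A)] $X$ is a Prym variety.
\item[\rm(B)] The theta-function of $X$ gives a dense solution to (\ref{E1}), (\ref{E2}).
\item[\rm(C)] There are vectors $a$, $V$, $U\ne0$, $W\notin\Lambda$, with $\ZZ W+\CC U$ Zariski dense in $X$, and constants $\alpha_j,\beta_j$, $\gamma_j\neq 0$ such that
\begin{equation}\label{Kum}
\begin{aligned}
(\p_V-\p_U^2+\alpha_1\p_U+\beta_1)K(\tfrac a2)&=\gamma_1K(\tfrac a2-W),\\
(\p_V+\p_U^2+\alpha_2\p_U+\beta_2)K(\tfrac{a-W}2)&=\gamma_2K(\tfrac{a+W}2).
\end{aligned}
\end{equation}
\end{itemize}
\end{theorem}

Earlier characterizations by soliton equations concern covers with two branch points, whose Prym varieties form a proper subvariety of the Prym locus for $g\ge5$. The BKP and Novikov--Veselov equations were shown to single them out locally or under additional assumptions \cite{Sh2,BD,Tai}, and I.~Krichever \cite{K} characterized them by a linear Schr\"odinger equation; see the review \cite{KS}. For unramified covers, the Kummer variety has quadrisecant planes \cite{F,BD}. There are criteria in terms of a one-parameter family of such planes \cite{D1} and in terms of infinite hierarchies \cite{LM}. The closest result is the criterion of S.~Grushevsky and I.~Krichever \cite{GK}, which uses a symmetric pair of quadrisecants built from four distinct points. Conditions (C) and (B) correspond to the limits in which three or all four of these points merge. They are not covered by \cite{GK}, and we do not use that paper. To our knowledge, no finite system of soliton equations was known to characterize Prym varieties of unramified covers.

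The argument has two parts. First, in Section 3, we prove (B)$\Rightarrow$(A). The curve is built order by order, as in \cite{AD}, from Bloch solutions of the linear problem, as in \cite{K}. The main new step is a conservation law which produces the Prym analogue of the prime form. Its divisor identifies $X$, and its values at the fixed points of $\sigma$ show how they are glued.

Second, in Section 4, we prove (A)$\Rightarrow$(C)$\Rightarrow$(B). The first of these implications is a limiting case of the identity of \cite{F,BD}. We also show that density cannot be omitted. (A similar assumption appears for Jacobians in \cite{D2}.)

Finally, we return to the question of \cite{AZ}. The spectral curve of a solution in $g$-dimensional theta-functions is generically an unramified double cover of genus $2g+1$. The dispersionless limit is the case $g=0$, and $\vartheta_1/\vartheta_4$ is its prime form.

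\section{The DKP equations}

\subsection{Operator formulation}

Let $S$ be the shift $n\to n+1$, let $\p=\p_x$, and put
$$
f=\log\tau_n,\qquad \phi=(S-1)f,\qquad u=2f_{xx},\qquad c=\tau_{n+1}\tau_{n-1}/\tau_n^2 .
$$
After division by $2\tau_n^2$ and $\tau_n\tau_{n+1}$ respectively, equations (\ref{E1}), (\ref{E2}) become $e_1=e_2=0$, where
\begin{align*}
e_1&=f_{xxxx}+6f_{xx}^2+3f_{yy}-4f_{xt}-12c,\\
e_2&=\phi_{xxx}+3\phi_x(u+\phi_{xx})+\phi_x^3+2\phi_t-6f_{xy}-3\phi_{xy}-3\phi_x\phi_y .
\end{align*}
The auxiliary linear problem (cf.\ \cite{T1}) for $\psi=\rho_n/\tau_n$ is $L_1\psi=L_2\psi=0$, where
\begin{equation}\label{lin}
\begin{aligned}
\tau_n^2\,L_1\psi&=(D_y-D_x^2)\,\rho_n\cdot\tau_n+2\rho_{n-1}\tau_{n+1},\\
\tau_n\tau_{n+1}\,L_2\psi&=(D_y+D_x^2)\,\rho_n\cdot\tau_{n+1}-2\rho_{n+1}\tau_n .
\end{aligned}
\end{equation}
Explicitly, $L_2=L_1+2H$ and
\begin{equation}\label{LH}
L_1=\p_y-\p^2-u+2cS^{-1},\qquad H=\p^2-\phi_x\p+b-S-cS^{-1},
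\end{equation}
with $b=u+\frac12(\phi_{xx}+\phi_x^2-\phi_y)$. For an arbitrary function $\tau$ one has
\begin{equation}\label{key}
[L_1,H]=2\phi_{xx}H+\mathcal E,\qquad -6\,\mathcal E=(S-1)e_1+2\p_xe_2 .
\end{equation}
The calculation is in the appendix. The $t$-derivatives cancel in $\mathcal E$.

The operator $e^{-\phi}H=\p\,e^{-\phi}\p+e^{-\phi}b-e^{-\phi}S-S^{-1}e^{-\phi}$ is formally self-adjoint. Hence any two solutions $\rho,\tilde\rho$ of the linear problem obey Green's identity
\begin{equation}\label{green}
(S-1)\,\frac{\rho_n\tilde\rho_{n-1}-\rho_{n-1}\tilde\rho_n}{\tau_n^2}
=\p_x\,\frac{D_x\,\rho_n\cdot\tilde\rho_n}{\tau_n\tau_{n+1}}\,.
\end{equation}

\subsection{Theta-functional formulation}

From now on $X$ is indecomposable, so that its theta-divisor $\Theta$ is irreducible. We write $a\equiv a'$ for $a-a'\in\Lambda$ and always assume $U\ne0$, $W\not\equiv0$. Put
$$
\theta_a(z)=\theta(z+a),\qquad \Theta_a=\{\theta_a=0\},\qquad \varphi_a=\theta_a/\theta .
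$$
For $\lambda\in\Lambda$ we have $\theta(z+\lambda)=C_\lambda e^{-\ell_\lambda(z)}\theta(z)$ with a linear form $\ell_\lambda$, so $\varphi_a$ has the constant multipliers $e^{-\ell_\lambda(a)}$. The standard facts that we use are collected in the appendix.

Let $\tau$ have the form (\ref{tau}). In the linear problem we set $t=0$. The coefficients of $L_1,L_2$ are abelian functions of $z=Z+nW+xU+yV$, on which $\p_x,\p_y,S$ act as $\p_U$, $\p_V$ and the translation by $W$. We look for Bloch solutions
\begin{equation}\label{bloch}
\psi=e^{px+Ey}\,w^n\,\varphi_a(z).
\end{equation}
With $\kappa=e^{Q_{nn}}$, $\bar p=p-Q_{nx}$, $\bar E=E-Q_{ny}$ (subscripts of $Q$ denote derivatives), the linear problem reads
\begin{align}
(D_V-D_U^2-2pD_U+E-p^2-2Q_{xx})\,\theta_a\cdot\theta&=-2\kappa w^{-1}\theta_{a-W}\,\theta_W,\label{I}\\
(D_V+D_U^2+2\bar pD_U+\bar E+\bar p^{\,2}+2Q_{xx})\,\theta_a\cdot\theta_W&=2w\,\theta_{a+W}\,\theta .\label{II}
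\end{align}
The substitution
\begin{equation}\label{act}
(a,p,E,w)\mapsto\bigl(a+\lambda,\;p+\ell_\lambda(U),\;E+\ell_\lambda(V),\;we^{\ell_\lambda(W)}\bigr)
\end{equation}
multiplies $\psi$ by a factor independent of $n,x,y$. So the parameters for which (\ref{I}), (\ref{II}) hold identically in $z$ form a closed analytic subset
$$
\mathcal B\subset(\CC^g\times\CC^2\times\CC^*)/\Lambda .
$$
Since $\theta$ is even, the change $z\to-z-W$ combined with
\begin{equation}\label{sigma}
\sigma(a,p,E,w)=(W-a,\,-\bar p,\,-\bar E,\,\kappa/w)
\end{equation}
interchanges (\ref{I}) and (\ref{II}). Thus $\sigma$ is an involution of $\mathcal B$.

We need two lemmas, both proved in the appendix. Let
$$
\Sigma=\{z\in X:\ \theta(z+nW+xU)=0\ \text{ for all } n\in\ZZ,\ x\in\CC\}.
$$

\begin{lemma}\label{codim}
For a dense solution, $\Sigma$ is empty or has codimension at least $3$ in $X$.
\end{lemma}

\begin{lemma}\label{integ}
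Assume that $\Sigma$ is empty or has codimension at least $3$. Let $G_1,G_2$ be meromorphic functions on $\CC^g$ with the same multipliers as $\varphi_\alpha$, such that $\theta^2G_1$ and $\theta\theta_WG_2$ are entire and
$$
\gamma\,G_1(z+W)-G_1(z)=(\p_U+\beta)G_2(z)
$$
for some $\beta\in\CC$, $\gamma\in\CC^*$.
\begin{itemize}
\item[\rm a)] If $\alpha\not\equiv0$, then $G_1=s\,(\p_U+\beta)\varphi_\alpha$ with a constant $s$.
\item[\rm b)] If $\alpha=0$, $\beta=0$, $\gamma=1$, then for some $A\in\CC^g$ and constants $C_1,C_2$
$$
G_1=\p_U\p_A\log\theta+C_1,\qquad G_2=\p_A\log(\theta_W/\theta)+C_2 .
$$
\end{itemize}
\end{lemma}

\section{From a solution to a Prym variety}

In this section (\ref{tau}) is a dense solution. Thus $\mathcal E=0$ and Lemma \ref{integ} is available.

\subsection{The spectral curve}

We first solve (\ref{I}), (\ref{II}) for large $p$. Put $p=1/\eps$, $E=p^2+\nu p$, $w=\mu p^2$. Conjugating $\eps L_1$ and $\eps^2L_2$ by $e^{px+Ey}w^n$, we obtain the operators
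\begin{align*}
\hat L_1&=\nu-2\p_U+\eps(\p_V-\p_U^2-u)+2\eps^3\mu^{-1}cS^{-1},\\
\hat L_2&=2(1-\mu S)+\eps(\nu+2\p_U-2\phi_x)+O(\eps^2).
\end{align*}
The equations to be solved are $R_1=R_2=0$, where $R_j=\hat L_j\varphi_a$. The $R_j$ are holomorphic in $(a,\nu,\mu,\eps)$ near the point $o=(0,0,1,0)$ and vanish at $o$. Their variations at $o$, with $\eps$ fixed, are
\begin{equation}\label{var}
\delta R_1=\delta\nu-2\p_U\p_{\delta a}\log\theta,\qquad
\delta R_2=-2\delta\mu-2\p_{\delta a}\log(\theta_W/\theta).
\end{equation}
Identity (\ref{key}) gives
\begin{equation}\label{comp}
\hat L_1R_2-\hat L_2R_1=2\phi_{xx}(\eps R_2-\eps^2R_1).
\end{equation}

Suppose that polynomials $a(\eps),\nu(\eps),\mu(\eps)$ starting at $o$ have been found for which $R_j=\eps^mG_j+O(\eps^{m+1})$. For $m=1$ the constants will do. The functions $G_1,G_2$ are periodic because $a(0)=0$, and $\theta^2G_1$, $\theta\theta_WG_2$ are entire by (\ref{lin}). The leading term of (\ref{comp}) is $(S-1)G_1=\p_UG_2$. By Lemma \ref{integ}\,b), the pair $(G_1,G_2)$ has the form (\ref{var}), so it can be removed by adding terms of order $\eps^m$ to $a,\nu,\mu$. By induction there is a formal solution. If $a=a_1\eps+a_2\eps^2+\dots$, then the coefficient of $\eps$ in $R_1$ is $-2\p_U\p_{a_1+U}\log\theta+\mathrm{const}$. Once it vanishes, the next coefficient is $-\p_U\p_{2a_2+V}\log\theta+\mathrm{const}$. Therefore
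\begin{equation}\label{jet}
a=-U\eps-\tfrac12V\eps^2+O(\eps^3).
\end{equation}

The linear map (\ref{var}) is injective. Evaluating $R_1,R_2$ at suitable points $z$, we can select $g+2$ scalar equations to which the implicit function theorem applies. They define a holomorphic arc, parametrized by $\eps$, which contains all solutions near $o$. Its Taylor series must be our formal solution, so the arc satisfies all the equations.

\begin{lemma}\label{ends}
Outside a compact set, $\mathcal B$ consists of this arc (with $\eps\neq0$) and its image under $\sigma$.
\end{lemma}

\begin{proof}
Take a sequence in $\mathcal B$ without limit points. We may assume that $a\to a_0$. By (\ref{I}), (\ref{II}),
\begin{align*}
(E-p^2)\,\theta_a\theta+2\kappa w^{-1}\theta_{a-W}\theta_W&=O(1+|p|),\\
(E+p^2)\,\theta_a\theta_W-2w\,\theta_{a+W}\theta&=O(1+|p|).
\end{align*}
Comparing divisors, we see that the two products in the first line are linearly independent in the limit unless $a_0\equiv W$, and those in the second line unless $a_0\equiv0$. If neither exception occurs, then $E\pm p^2$ and $w^{\pm1}$ are $O(1+|p|)$. Then $p$, $E$, $w^{\pm1}$ are bounded, which is impossible. Applying $\sigma$ if necessary, we may thus assume $a_0=0$. The first line gives $E-p^2=O(1+|p|)$ and $w^{-1}=O(1+|p|)$, and the second gives $w=O(1+|p|^2)$. Hence $p\to\infty$ and $\nu$ is bounded. The second line divided by $p^2$ shows that $\mu\to1$, and then $R_1=0$ shows that $\nu\to0$. So the sequence tends to $o$.
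\end{proof}

Take the irreducible component of $\mathcal B$ that contains the arc, normalize it and fill in its ends. By Lemma \ref{ends} we get a compact Riemann surface $\Gamma$. Let $P_+\in\Gamma$ be the point $\eps=0$, and let $P_-$ be the other end of $\mathcal B$. The functions $a,p,E,w$ are multivalued on $\Gamma$, with monodromy (\ref{act}). The differential $d\log w$ is single-valued, has residue $-2$ at $P_+$, and can have another pole only at $P_-$. Therefore $P_-\in\Gamma$, and $\sigma$ is an involution of $\Gamma$ exchanging $P_\pm$. The function $p$ has simple poles at $P_\pm$, while $w$ has a double pole at $P_+$ and a double zero at $P_-$. We have obtained a map
$$
a:\Gamma\to X,\qquad a(P_+)=0,\quad a(P_-)=W,\quad a\circ\sigma=W-a .
$$
Let $J$ be the Jacobian of $\Gamma$. The image of the induced homomorphism $a_*:J\to X$ contains $W$ and, by (\ref{jet}), is tangent to $U$ and $V$. So $a_*$ is onto.

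\subsection{The prime form}

For $q,r\in\Gamma\setminus\{P_\pm\}$ we write $a_q,p_q,\dots$ for the values of $a,p,\dots$ at $q$ and put
\begin{align*}
N(q,r)&=w_r^{-1}\theta_{a_q}\theta_{a_r-W}-w_q^{-1}\theta_{a_q-W}\theta_{a_r},\\
M(q,r)&=\theta^2\,(\p_U+\beta)\varphi_\alpha,\qquad \alpha=a_q+a_r-W,\quad\beta=p_q+p_r-Q_{nx}.
\end{align*}
Substitute the Bloch solutions at $q$ and $r$ into (\ref{green}) and cancel the common exponential. The result is the equation of Lemma \ref{integ} with $G_1=N/\theta^2$ and $\gamma=w_qw_r/\kappa$. Consequently
\begin{equation}\label{fay}
N(q,r)=s(q,r)\,M(q,r),
\end{equation}
where $s$ is a skew-symmetric multivalued meromorphic function on $\Gamma\times\Gamma$ that does not depend on $z$. We call it the prime form. When $q$ goes round a cycle along which $a_q\to a_q+\lambda$, it is multiplied by $e^{\ell_\lambda(a_r-W)}$. On the sheets where $a(P_+)=0$, $a(P_-)=W$ we have, for any $q\ne P_\pm$,
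\begin{equation}\label{asym}
s(q,r)\sim-\frac1{p_rw_q}\quad(r\to P_+),\qquad s(q,r)\sim\frac1{p_rw_r}\quad(r\to P_-).
\end{equation}

\begin{lemma}\label{divisor}
Let $\Delta$ be the diagonal and $\Delta_\sigma$ the graph of $\sigma$. The divisor of $s$ is
$$
\Delta-\Delta_\sigma+(P_+-P_-)\times\Gamma+\Gamma\times(P_+-P_-).
$$
\end{lemma}

\begin{proof}
The last two terms come from (\ref{asym}). Any other component is a curve along which $N$ or $M$ vanishes identically in $z$.

If $N(q,r)=0$ for all $z$, then $a_q\equiv a_r$ and, on the same sheet, $w_q=w_r$. A curve of such pairs is not a fibre, since $a$ is not constant. So it contains points with $q\to P_+$. Then $w_r\to\infty$ and $r\to P_+$. But $a$ is injective near $P_+$, so the curve is $\Delta$. If $M(q,r)=0$ for all $z$, then $\p_U\log\varphi_\alpha$ is constant. Hence $\alpha\equiv0$, and $(a,p)$ takes the same value at $q$ and at $\sigma r$. As $q\to P_+$ this forces $\sigma r\to P_+$, and the curve is $\Delta_\sigma$.

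Let a prime denote the derivative in $q$. On $\Delta$ and on $\Delta_\sigma$ respectively,
$$
N'=w^{-1}\theta_a\theta_{a-W}\Bigl(\p_{a'}\log\frac{\theta_a}{\theta_{a-W}}+\frac{w'}{w}\Bigr),
\qquad M'=\theta^2\bigl(\p_U\p_{a'}\log\theta+p'\bigr).
$$
These are non-zero when $a'\ne0$, so both zeros are simple.
\end{proof}

For $z\notin\Theta$ consider the kernel
$$
\Psi_z(q,r)=s(q,r)\,\theta(z+a_q+a_r-W).
$$
In each argument it has the multipliers of $\theta(z+a)$. By Lemma \ref{divisor} it is a skew-symmetric meromorphic section of $\cM\boxtimes\cM$, where $\cM=\mathcal O(a^*\Theta_z+P_--P_+)$, with the divisor
\begin{equation}\label{div}
(a_q+a_r-W)^*\Theta_z+\Delta-\Delta_\sigma .
\end{equation}
Let $\iota:X\to J$, $\iota(\xi)=a^*(\Theta-\Theta_\xi)$, be the adjoint of $a_*$. Restricting (\ref{div}) to a fixed $r$, we find $\iota(a_r-W)=r-\sigma r+P_+-P_-$. In other words,
\begin{equation}\label{corr}
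\iota\,a_*=1-\sigma .
\end{equation}
Since $a_*\sigma=-a_*$ and $a_*$ is onto, this implies $a_*\iota=2$. Thus $\iota$ is an isogeny of $X$ onto $(1-\sigma)J$, and the Riemann forms are related by
\begin{equation}\label{twice}
\langle\iota\lambda,\iota\lambda'\rangle_J=2\langle\lambda,\lambda'\rangle_X .
\end{equation}
If $\sigma$ has no fixed points, then $(1-\sigma)J$ is the Prym variety, and $J$ induces on it twice the principal polarization. In this case (\ref{twice}) shows that $\iota$ is an isomorphism onto it, and (A) is proved.

\subsection{The fixed points of the involution}

Now let $\sigma$ have $2k>0$ fixed points $q_1,\dots,q_{2k}$. Write $a_i,p_i,E_i,w_i$ for the values at $q_i$. The relation $a_*\iota=2$ says that $a_*[\Gamma]$ is twice the minimal class; such curves were studied in \cite{W}. We need the following additional information.

\begin{lemma}\label{pairs}
Each of the points $a_i\in X$ is the image of exactly two fixed points.
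\end{lemma}

\begin{proof}
It suffices to show that no three of the $a_i$ coincide and that at most $k$ of them are distinct.

\emph{Step 1.} Suppose $a_1\equiv a_2\equiv a_3$. Join $q_1$ to $q_j$, $j=2,3$, by paths $c_j$ in general position, and put $\lambda_j=\int_{c_j}da\in\Lambda$. The cycles $d_j=c_j-\sigma c_j$ satisfy $a_*d_j=2\lambda_j$, so $d_j=\iota\lambda_j$ by (\ref{corr}). By (\ref{twice}) their intersection number is even. But they cross once at $q_1$, and their other intersection points are paired by $\sigma$. This is a contradiction.

\emph{Step 2.} We show that for $z\notin\Theta$ the vectors $\bigl(\Psi_z(q_i,r)\bigr)_{i=1}^{2k}$, $r\in\Gamma$, span a space of dimension at most $k$. In a local coordinate,
\begin{equation}\label{varrho}
\Psi_z(q,\sigma r)=\frac{\varrho(q)}{q-r}+O(1),\qquad r\to q,
\end{equation}
where $\varrho$ is a section of $\cM\otimes\sigma^*\cM\otimes\omega_\Gamma^{-1}$. The first term of (\ref{div}) does not meet $\Delta_\sigma$, and $\Delta$ meets it transversally at the points $(q_i,q_i)$. So the divisor of $\varrho$ is $q_1+\dots+q_{2k}$. For general $r,r'$ consider the differential in $q$
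$$
\Psi_z(q,\sigma r)\,\Psi_z(r',\sigma q)/\varrho(q).
$$
Its residues at $q=r$ and $q=r'$ are $\pm\Psi_z(r',\sigma r)$ and cancel. The remaining residues give
$$
\sum_{i=1}^{2k}h_i\,\Psi_z(q_i,\sigma r)\,\Psi_z(q_i,r')=0,
$$
with $h_i\ne0$ independent of $r,r'$. Thus the span is isotropic for a non-degenerate quadratic form on $\CC^{2k}$.

\emph{Step 3.} Fix a very general $Z$. Let $\boldsymbol\rho_n(x,y)\in\CC^{2k}$ be the vector formed by the functions $\rho_n=\tau_n\psi$ of the Bloch solutions at $q_1,\dots,q_{2k}$. We show that its components span a space of functions of $(n,x,y)$ of dimension at most $k$. For $z=Z+xU$ let $\mathcal V(x)$ be the span of the vectors
$$
\mathbf s_r(x)=\Bigl(e^{(p_i+p_r-Q_{nx})x}\,\Psi_z(q_i,r)/\theta(z)\Bigr)_{i=1}^{2k},\qquad r\ \text{general}.
$$
By Step 2, $\dim\mathcal V(x)\le k$. By (\ref{fay}), $\p_x\mathbf s_r$ is a linear combination of $\boldsymbol\rho_0(x,0)$ and $\boldsymbol\rho_{-1}(x,0)$. By (\ref{asym}), these two vectors are limits of multiples of $\mathbf s_r$ as $r\to P_-$ and $r\to P_+$, so they lie in $\mathcal V(x)$. Hence $\p_x\mathbf s_r\in\mathcal V(x)$, and $\mathcal V(x)$ is constant on a disc where its dimension is maximal.

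It follows that there are $k$ independent linear combinations of our $2k$ solutions, with constant coefficients, that vanish for $y=0$, $n=0,-1$ and all $x$. The equation $H\psi=0$ is a second order recurrence in $n$, so they vanish at $y=0$ for all $n$. The equation $L_1\psi=0$ then shows that all their $y$-derivatives vanish. So they are identically zero.

\emph{Step 4.} Since $\sigma q_i=q_i$, we have $\lambda_i=2a_i-W\in\Lambda$, and by (\ref{act}), (\ref{sigma})
$$
2p_i=Q_{nx}+\ell_{\lambda_i}(U),\qquad 2E_i=Q_{ny}+\ell_{\lambda_i}(V),\qquad w_i^2=\kappa\,e^{\ell_{\lambda_i}(W)} .
$$
For even $n$ the $i$-th component of $\boldsymbol\rho_n$ is therefore, up to a constant and a factor independent of $i$,
$$
e^{\ell_{\lambda_i}(z)/2}\,\theta\bigl(z+\tfrac12W+\tfrac12\lambda_i\bigr),\qquad z=Z+nW+xU+yV .
$$
This is a multiple of the theta-function with the half-integer characteristic $\lambda_i/2$, evaluated at $z+W/2$. Theta-functions with distinct such characteristics are linearly independent sections of one line bundle on $\CC^g/2\Lambda$, and the points $z$ with even $n$ are Zariski dense there. By Step 3 at most $k$ characteristics occur. So at most $k$ of the $a_i$ are distinct in $X$.
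\end{proof}

Glue the fixed points in the pairs given by Lemma \ref{pairs}, and call the resulting nodal curve $\Gamma'$. The map $a$ descends to $\Gamma'$. Hence the formula $\xi\mapsto a^*(\Theta-\Theta_\xi)$ lifts $\iota$ to a homomorphism $\iota':X\to\Pic^0\Gamma'$. Its image is connected and $\sigma$ acts on it by $-1$, so it lies in the Prym variety $P$ of $(\Gamma',\sigma)$. The map $P\to(1-\sigma)J$ is an isogeny which pulls the polarization of $J$ back to twice the principal polarization of $P$. By (\ref{twice}), $\iota':X\to P$ is an isogeny preserving the principal polarizations, and therefore an isomorphism. This completes the proof of (B)$\Rightarrow$(A).

\section{Solutions and examples}

\subsection{From a Prym variety to a solution}

We prove (A)$\Rightarrow$(C). Let $X\subset\Pic^0\Gamma'$ be the Prym variety of $(\Gamma',\sigma)$, let $\Gamma$ be the normalization of $\Gamma'$, and let $\iota:X\to J$ be the natural map. Choose a general point $P_+$ and put $P_-=\sigma P_+$,
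$$
a_q=q-\sigma q-P_++P_-\in X,\qquad W=a(P_-)=2(P_--P_+).
$$
The map $a$ extends to $\Gamma$. As $q$ tends to either branch of a node, $q-\sigma q$ tends to the trivial bundle on $\Gamma$ glued with the sign $-1$ at that node. So $a$ descends to $\Gamma'$.

Relations (\ref{corr}), (\ref{twice}) hold by construction. For the adjoint $\iota^\dagger$ of $\iota$ they give $2a_*=\iota^\dagger\iota a_*=\iota^\dagger(1-\sigma)=2\iota^\dagger$. Hence $a_*$ is adjoint to $\iota$, and
\begin{equation}\label{pull}
a^*(\Theta-\Theta_\xi)=\xi\quad\text{in }\Pic^0\Gamma',\qquad \xi\in X.
\end{equation}
Indeed, the two sides agree in $J$, and every homomorphism from $X$ to $(\CC^*)^k$ is trivial. Define $U,V$ by (\ref{jet}), with any local coordinate $\eps$ at $P_+$. The curve $a(\Gamma)$ generates $X$, and $X$ has only countably many abelian subvarieties. So for very general $P_+$ the line $\CC U$ is Zariski dense and $W\not\equiv0$.

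Next we show that
\begin{equation}\label{can}
\omega_{\Gamma'}\cong\mathcal O\bigl(a^*\Theta_z+a^*\Theta_{-z-W}\bigr).
\end{equation}
The right-hand side does not depend on $z$, so let $z$ be general. It equals $\cM\otimes\sigma^*\cM$, where $\cM=\mathcal O(a^*\Theta_z+P_--P_+)$ is now a bundle on $\Gamma'$. By (\ref{pull}), the restriction of the divisor (\ref{div}) to a general $r$ is a divisor of $\cM$ on $\Gamma'$. By the seesaw principle, (\ref{div}) is the divisor of a section $\Psi$ of the pull-back of $\cM\boxtimes\cM$ to $\Gamma\times\Gamma$. This section is skew-symmetric, since it has a simple zero on $\Delta$, and $\Psi(q_i,r)=\Psi(q_j,r)$ for each glued pair $q_i,q_j$. Near $(q_i,q_i)$, in a coordinate in which $\sigma=-1$,
$$
\Psi(q,r)=v_i(q,r)\,\frac{q-r}{q+r},\qquad v_i(0,0)\ne0 .
$$
Hence $\Psi(q_j,q_i)=\lim_{r\to q_i}\Psi(q_i,r)=-v_i(0,0)$, and skew-symmetry gives $v_j(0,0)=-v_i(0,0)$. The section $\varrho$ defined by (\ref{varrho}) vanishes only at the fixed points, and $1/\varrho$ has residue $1/(2v_i(0,0))$ at $q_i$. The residues at the two branches of each node are opposite, which proves (\ref{can}).

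Fix a general $q$ and consider $\theta(z+a_r)\,\theta(z+a_q-W-a_r)$ as a function of $r$. Its multipliers do not depend on $z$. By (\ref{pull}) and (\ref{can}) it is a section of $\omega_{\Gamma'}(q-\sigma q+3P_+-3P_-)$. So there is a multivalued differential, independent of $z$, with a triple pole at $P_+$ and a simple pole at $q$, whose product with this function is single-valued and has opposite residues at glued points. Near $P_+$ the function equals
$$
\bigl(1+\eps D_U+\tfrac12\eps^2(D_V+D_U^2)+\dots\bigr)\,\theta_{a_q-W}\cdot\theta .
$$
The residue theorem, followed by the shift $z\to z+W$, gives for $a=a_q$
\begin{equation}\label{K2}
(D_V+D_U^2+\alpha_2D_U+\beta_2)\,\theta_a\cdot\theta_W=\gamma_2\,\theta_{a+W}\theta,\qquad\gamma_2\ne0 .
\end{equation}
The same relation for $\sigma q$ becomes, after the change $z\to-z-W$,
\begin{equation}\label{K1}
(D_V-D_U^2+\alpha_1D_U+\beta_1)\,\theta_a\cdot\theta=\gamma_1\,\theta_{a-W}\theta_W,\qquad\gamma_1\ne0 .
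\end{equation}
By the addition formula, these two relations are equivalent to (\ref{Kum}).

It remains to prove (C)$\Rightarrow$(B). Put $Q_{xx}=0$. Then $p,E,w$ and $Q_{nn},Q_{nx},Q_{ny}$ can be chosen so that (\ref{K1}), (\ref{K2}) coincide with (\ref{I}), (\ref{II}). Let the other coefficients of $Q$ and the vector $T$ be zero for the moment. The linear problem has a non-zero solution, so $\mathcal E=0$ by (\ref{key}). That is, $(S-1)e_1=\p_U(-2e_2)$. The set $\Sigma$ is empty because $\ZZ W+\CC U$ is dense. Lemma \ref{integ}\,b) gives a vector $T$ and constants $C_1,C_2$ such that
$$
e_1=4\bigl(\p_U\p_T\log\theta+C_1\bigr),\qquad e_2=-2\bigl(\p_T\log(\theta_W/\theta)+C_2\bigr).
$$
With this $T$ and with $Q_{xt}=C_1$, $Q_{nt}=C_2$, the terms $-4f_{xt}$ and $2\phi_t$ cancel these expressions. So (\ref{tau}) is a dense solution, and the Theorem is proved.

\subsection{Solutions that are not dense}

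The following example is of the same kind as those in \cite{BD,Sh2}. Let an indecomposable $X$ contain an elliptic curve $Y$ with $\Theta\cdot Y=2$. The Kummer map has degree two on $Y$ and $2\Theta\cdot Y=4$, so the image of $Y$ is a smooth conic. Take $U$ tangent to $Y$, a general $W\in\CC U$, and $V=T=0$. Equations (\ref{E1}), (\ref{E2}) become
\begin{gather*}
(\p_U^4+12Q_{xx}\p_U^2+C)K(0)=24\kappa K(W),\\
\bigl(\p_U^3+3Q_{nx}\p_U^2+3(Q_{nx}^2+2Q_{xx}-Q_{ny})\p_U+C'\bigr)K(W/2)=0,
\end{gather*}
where $C$ and $C'$ can be given any values by the choice of $Q_{yy}$ and $Q_{nt}$. All these vectors lie in the three-dimensional space spanned by the conic. The vectors $K,\p_U^2K,\p_U^4K$ at $0$ form a basis of this space, and $K(W)$ is not in the span of the first two. The vectors $K,\p_UK,\p_U^2K$ at $W/2$ also form a basis. So both equations can be solved for $Q$.

Such varieties are obtained by gluing $Y$ to any abelian variety of dimension $g-1$ with a polarization of type $(1,\dots,1,2)$, and the general one is indecomposable. They depend on $1+g(g-1)/2$ parameters, while the closure of the Prym locus has dimension at most $3g$. For $g\ge7$ the general one is therefore not a Prym variety, and density cannot be dropped from (B).

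Any four general points of $Y$ also give a symmetric pair of quadrisecants, both lying in the plane of the conic. So the criterion of \cite{GK}, in the form stated in its arXiv version, needs a non-degeneracy assumption as well.

\subsection{A connection with the dispersionless hierarchy}

The formulas of Sections 2 and 3 make sense for $g=0$, when $\theta=1$. Put $(t_0,t_1,t_2,t_3)=(2n,x,y,t)$ and $Q=\frac12\sum F_{ij}t_it_j$. Then (\ref{E1}), (\ref{E2}) are the first two dispersionless equations of \cite{AZ} for the Hessian $F_{ij}$ of the free energy. Set $R=e^{F_{00}}$, $\tilde p=p-F_{01}$, $\tilde w=w/R^2$. Eliminating $E$ from (\ref{I}), (\ref{II}), we get
$$
\tilde p^{\,2}=R^2(\tilde w+\tilde w^{-1})+F_{02}-2F_{11}-F_{01}^2 .
$$
This is Takasaki's curve. The involution (\ref{sigma}) is $(\tilde p,\tilde w)\mapsto(-\tilde p,1/\tilde w)$, and it has no fixed points when the curve is smooth. In the uniformization $\tilde w=\vartheta_4^2(v)/\vartheta_1^2(v)$ of \cite{AZ} it is the shift of $v$ by half of the modular parameter. The identity used there to merge the two generating equations gives for our prime form
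$$
s(q,r)=\frac{w_r^{-1}-w_q^{-1}}{\tilde p_q+\tilde p_r}
=-R^{-3}\,\frac{\vartheta_1(v_q)}{\vartheta_4(v_q)}\,\frac{\vartheta_1(v_r)}{\vartheta_4(v_r)}\,
\frac{\vartheta_1(v_q-v_r)}{\vartheta_4(v_q-v_r)}\,.
$$
The numerator and the denominator of the last factor are the terms $\Delta$ and $\Delta_\sigma$ of Lemma \ref{divisor}. The elliptic L\"owner equation of \cite{AZ} contains half of the modular parameter, that is, it is written on the quotient $\Gamma/\sigma$.

\section{Concluding remarks}

The first two DKP equations play the same role for Prym varieties of unramified covers as the KP equation plays for Jacobians. The curve and its involution are recovered from a solution as the set of Bloch multipliers. This also accounts for the elliptic functions in the dispersionless limit: that limit leaves only the Gaussian factor of the tau-function, and an unramified double cover whose Prym variety is a point has genus one.

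We have not classified the solutions that are not dense. For them $\Sigma$ may have codimension two, and Lemma \ref{integ} does not apply. We expect that they come from covers with several branch points whose Prym varieties are proper abelian subvarieties of $X$. The example of Section 4.2 fits this pattern, with $Y$ regarded as a double cover of the line branched at four points.

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\subsection*{Theta-functions and Prym varieties}

Let $\Lambda=\ZZ^g+\Pi\ZZ^g$, where $\Pi$ is symmetric with positive imaginary part, and
$$
\theta(z)=\sum_{m\in\ZZ^g}e^{\pi i(m,\Pi m)+2\pi i(m,z)} .
$$
For $\lambda=m+\Pi m'$ one has $\ell_\lambda(z)=2\pi i(m',z)$. We assume $X$ indecomposable and use the following facts; see \cite{BL} unless another source is given.
\begin{itemize}
\item[a)] $\Theta_a\ne\Theta$ for $a\not\equiv0$, and no non-zero constant vector field is tangent to $\Theta$. In particular, $\p_U\p_A\log\theta$ is not constant for $A\neq0$.
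\item[b)] $\Theta$ is a normal variety \cite{EL}.
\item[c)] The sections of $\mathcal O(\Theta_\alpha)$ over $\Theta$ are the multiples of $\theta_\alpha$ if $\alpha\not\equiv0$, and the derivatives $\p_A\theta$ if $\alpha=0$. This follows from the exact sequence of restriction to $\Theta$.
\item[d)] $\theta(z+\xi)\theta(z-\xi)=(K(z),K(\xi))$. The components of $K$ are linearly independent, and the Kummer map identifies only $z$ and $-z$.
\item[e)] For a map $a:\Gamma\to X$, the homomorphism $\xi\mapsto a^*(\Theta-\Theta_\xi)$ is adjoint to $a_*$ with respect to the principal polarizations.
\item[f)] Let $\Gamma'$ be obtained from $\Gamma$ by gluing the fixed points of $\sigma$ in pairs. The identity component $P$ of $\ker(1+\sigma)\subset\Pic^0\Gamma'$ is an abelian variety, and $P\to(1-\sigma)J$ is an isogeny. The pull-back to $P$ of the polarization of $J$ is twice a principal one. The principally polarized varieties so obtained lie in the closure of the locus of those with $\Gamma'=\Gamma$ \cite{M,B}.
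\end{itemize}

\subsection*{Proof of identity (\ref{key})}

From (\ref{LH}),
\begin{align*}
[L_1,H]={}&2\phi_{xx}\p^2+(\phi_{xxx}-\phi_{xy}+2u_x-2b_x)\,\p-(Su-u)\,S\\
&+\bigl(2\phi_xc_x-c_y-c_{xx}+c\,(S^{-1}-1)(2b-u)\bigr)S^{-1}\\
&+b_y-b_{xx}+u_{xx}-\phi_xu_x+2(Sc-c).
\end{align*}
The coefficient of $\p$ is $-2\phi_x\phi_{xx}$ by the definition of $b$, and $Su-u=2\phi_{xx}$. With $\delta=\log c=(1-S^{-1})\phi$ we have
$$
(S^{-1}-1)(2b-u)=-2\phi_{xx}+\delta_{xx}+\delta_x^2-2\phi_x\delta_x+\delta_y ,
$$
so the coefficient of $S^{-1}$ is $-2\phi_{xx}c$. Thus $[L_1,H]-2\phi_{xx}H$ is multiplication by
\begin{align*}
\mathcal E={}&u_y+\phi_{xxy}+(\phi_x\phi_y)_x-\tfrac12\phi_{yy}-\tfrac12\phi_{xxxx}-2\phi_{xx}^2-\phi_x\phi_{xxx}\\
&-\phi_xu_x-2u\phi_{xx}-\phi_x^2\phi_{xx}+2(Sc-c).
\end{align*}
On the other hand,
$$
(S-1)e_1=\phi_{xxxx}+6\phi_{xx}(u+\phi_{xx})+3\phi_{yy}-4\phi_{xt}-12(Sc-c).
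$$
Adding $2\p_xe_2$ gives $-6\mathcal E$.

\subsection*{Proof of Lemma \ref{codim}}

The argument is modelled on the treatment of the singular locus for the KP equation in \cite{Sh1,Mar}. Since $\Sigma\subset\Theta\cap\Theta_W$, its codimension is at least two. The union of its components of codimension two is invariant under $\ZZ W+\CC U$. We show that $V$ is tangent to each such component $\Sigma_0$. Their union is then invariant under a dense subgroup, and so is empty.

Suppose $V$ is not tangent to $\Sigma_0$. Near a general point of $\Sigma_0$ choose coordinates $(x,y,\zeta,\dots)$ in which $\p_U=\p_x$, $\p_V=\p_y$ and $\Sigma_0=\{y=\zeta=0\}$. No $\theta_{nW}$ vanishes identically on $\zeta=0$, because $V$ is not tangent to $\Theta$. Let $m\ge1$ be the smallest of the orders in $y$ of the functions $\theta_{nW}|_{\zeta=0}$. Translating $\Sigma_0$ by a multiple of $W$, we may assume that it is attained at $n=0$. The ideal $I=(\zeta,y^m)$ contains $\theta$ and $\theta_{\pm W}$ and is stable under $\p_x$. Equation (\ref{E1}) has the form
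$$
(D_U^4+12Q_{xx}D_U^2+3D_V^2-4D_UD_T+\mathrm{const})\,\theta\cdot\theta=24\kappa\,\theta_W\theta_{-W},
$$
and therefore
\begin{equation}\label{I2}
3\bigl(\theta\,\p_y^2\theta-(\p_y\theta)^2\bigr)-4\bigl(\theta\,\p_x\p_T\theta-\p_x\theta\,\p_T\theta\bigr)\in I^2 .
\end{equation}
Restriction to $\Sigma_0$ gives $\p_y\theta=0$ there, so $m\ge2$. Write $\theta=\zeta h_1+y^mh_2$, where $h_2$ does not depend on $\zeta$ and does not vanish identically on $\Sigma_0$. Being normal, $\Theta$ is smooth at a general point of $\Sigma_0$, so $h_1$ does not vanish identically on $\Sigma_0$ either.

Now expand (\ref{I2}) in $\zeta$ and $y$ and take the coefficient of $\zeta y^{m-2}$. For elements of $I^2$ it is zero. The term $(\p_y\theta)^2$ does not contribute. Nor does the second bracket, which is congruent to $\zeta^2(h_1\p_T\p_xh_1-\p_xh_1\p_Th_1)$ modulo $y^{m-1}$. The remaining term contributes $3m(m-1)h_1h_2\ne0$, a contradiction.

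\subsection*{Proof of Lemma \ref{integ}}

Put $\nabla=\p_U+\beta$. Since $U$ is not tangent to $\Theta$, we have:
\begin{quote}
$(*)$\quad if a meromorphic function $\Phi$ has a pole along a translate of $\Theta$, then so does $\nabla\Phi$.
\end{quote}
Call a point \emph{good} if near it there is a function $\Phi$ such that $\theta\Phi$ and $G_1-\nabla\Phi$ are holomorphic. By $(*)$, such a $\Phi$ is unique up to a holomorphic term. We claim that every point outside $\Sigma$ is good.

Points outside $\Theta_W$ are good, with $\Phi=-G_2$.

Let $\theta(z_0+xU)$ be not identically zero in $x$. Take linear coordinates $(x,z')$ centred at $z_0$ with $\p_x=\p_U$, and a small polydisc such that $\theta\ne0$ on $|x|=x_0$. For general $z'$ the zeros of $\theta$ in the disc lie outside $\Theta_W$, so $e^{\beta x}G_1\,dx$ has no residues. By continuity this holds for all $z'$. Hence $\Phi=e^{-\beta x}\int_{x_0}^xe^{\beta x}G_1\,dx$ is single-valued and holomorphic outside $\Theta$. Near a general point of $\Theta$ it differs from $-G_2$ by a holomorphic function. So $\theta\Phi$ is holomorphic outside a set of codimension two, and thus everywhere. The point $z_0$ is good.

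If $z_0$ is good, put $\Phi_1=\gamma^{-1}(\Phi+G_2)$. Then $\nabla\Phi_1-G_1(z+W)$ is holomorphic near $z_0$. By $(*)$, $\Phi_1$ has no pole along $\Theta$, so $\theta_W\Phi_1$ is holomorphic. This says that $z_0+W$ is good. The argument is reversible, and the claim follows.

The local functions $\theta\Phi$ therefore define a section of $\mathcal O(\Theta_\alpha)$ over $\Theta\setminus\Sigma$. It extends to $\Theta$, because $\Theta$ is normal and $\Sigma$ has codimension at least two in it. By fact c) we may take globally $\Phi=s\varphi_\alpha$ in case a), and $\Phi=\p_A\log\theta$ in case b). The entire function $G_1-\nabla\Phi$ has the multipliers of $\varphi_\alpha$. So it is zero in case a) and constant in case b). In the latter case the abelian function $G_2-\p_A\log(\theta_W/\theta)$ is annihilated by $\p_U$. By $(*)$ it has no poles, and so it is constant.

\end{document}
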